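# Logarithmic superdiffusivity of self-repelling motion in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the "true" self-avoiding walk on $\mathbb Z^2$, for jump rates with linear odd part, and the self-repelling Brownian polymer in $\mathbb R^2$, both in their stationary environments. We prove that at every strength of repulsion the mean-square displacement is of order $t\sqrt{\log t}$, as conjectured by Tóth and Valkó. For the polymer that is repelled in one direction only, we prove the conjectured $t(\log t)^{2/3}$ law, with its constant and a Gaussian limit. The proofs use the second-order flow of the diffusivity to build a trial function one scale at a time. An exact antisymmetry controls the remainder on all scales at once.

## 1 Introduction

A particle that is pushed away from the places it has visited can spread faster than one that diffuses freely. Amit, Parisi and Peliti [1] introduced the "true" self-avoiding walk to model this effect. Renormalisation group calculations [1, 14] predict that its critical dimension is two, where diffusion acquires a logarithmic correction. The continuum counterpart of the walk is the self-repelling Brownian polymer [9]. In this paper, we determine the order of the correction for both processes.

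The occupation field seen from the particle has an explicit stationary law [10, 15, 16], and we work in stationarity throughout. In dimensions $d\ge3$, Horváth, Tóth and Vető [10] proved diffusive behaviour. For $d=2$, Tóth and Valkó [16] conjectured that the mean-square displacement is of order $t\sqrt{\log t}$, and of order $t(\log t)^{2/3}$ for an anisotropic variant. In the sense of Laplace transforms, they proved the upper bound $t\log t$ for both polymers, and the respective lower bounds $t\log\log t$ and $t\sqrt{\log t}$. Cannizzaro and Giles [5] proved an invariance principle for the isotropic polymer when the coupling vanishes like $1/\log t$, a regime in which the correction stays bounded. To our knowledge these are the best previous results. More is known for diffusion in a divergence-free drift [2, 6, 8], asymmetric exclusion [13, 17] and the stochastic Burgers equation [7]. Motion in a frozen log-correlated potential is a different problem, studied in [3].

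We prove both conjectures, pointwise in time and at every fixed coupling. In the anisotropic case we also find the constant and the limit law. In the isotropic case we find the constant only for the polymer, and only up to a factor that tends to one with the coupling. We do not treat a flat initial environment, or jump rates whose odd part is nonlinear.

The method resembles the second-order perturbative renormalisation of Bauerschmidt, Brydges and Slade [4]. The marginal part of each second-order term is absorbed in a running constant, and an explicit correction keeps the form of the ansatz stable from scale to scale. The generator calculus and time reversal come from [10, 15, 16]. Correctors built as products over ordered scales appear in the work of Chatzigeorgiou, Morfe, Otto and Wang [8]. The new ingredient is a choice of correction that removes the singularity at zero total momentum, an obstacle encountered in [5].

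Section 2 explains the approach at a formal level. Section 3 contains the definitions and Section 4 the main results. In Section 5 we deduce the theorems from a remainder estimate, which is proved in Section 6.

## 2 Perturbative renormalisation

This section provides motivation and is not used in the proofs.

Consider the isotropic polymer with coupling $g$, and divide its environment into momentum shells $L^{-j-1}<|q|\le L^{-j}$. Suppose that the shells before the $j$th have produced a diffusivity $D_j$. To second order, the $j$th shell increases the decay rate of a plane wave of much smaller momentum $P$ by

$$
\int_{\text{shell}}\frac{(q\cdot P)^2}{D_j|q+P|^2}\,\frac{g\,dq}{(2\pi)^2|q|^2}\approx\frac{g\log L}{4\pi D_j}\,|P|^2 .
$$

We absorb this local term in $D_{j+1}$. The running coupling $g_j=g/D_j^2$ then obeys $g_{j+1}\approx g_j-\beta g_j^2$ with $\beta=(\log L)/2\pi$, which is the recursion found for the quartic coupling in [4]. In the variable $D^2$ the flow is linear, and at $L^{2j}=t$ it gives $D^2\approx1+\frac g{4\pi}\log t$.

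The correction behind this calculation attaches one new momentum $q$ to the wave, with amplitude $q\cdot P/(D|q+P|^2)$. Under translations the result is again a plane wave, so it can be corrected in the same way at a still higher momentum. This produces a sum over increasing chains of momenta.

The remainder must be measured with the weight $|z|^{-2}$, where $z$ is the total momentum. A new momentum can almost cancel those already present, and $\int|z|^{-2}dz$ diverges at the origin. For a divergence-free drift the vertex vanishes there, but for a gradient drift it does not.

We therefore replace $q\cdot P$ in the correction by $(q+\frac12P)\cdot P$. The difference is irrelevant when $|q|\gg|P|$, and the new expression is exactly odd under $q\mapsto-P-q$. A pair of momenta that brings the total to zero can be created in two orders, and the two contributions now cancel.

## 3 Setup and definitions

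### 3.1 The models

Fix $g>0$. Each model consists of a position $X_t$, with $X_0=0$, and a potential

$$
\eta_t(x)=\eta_0(x)+g\int_0^tV(x-X_s)\,ds. \tag{3.1}
$$

*The walk.* Here $x\in\mathbb Z^2$ and $V=\delta_0$. The particle jumps from $x$ to a neighbour $y$ at rate $w(\eta_t(x)-\eta_t(y))$. The function $w:\mathbb R\to(0,\infty)$ is continuous and polynomially bounded, and $w(a)-w(-a)=a$. An example is $1+\max\{a,0\}$, and any other positive slope can be absorbed in $g$. The even part $w_0(a)=\frac12(w(a)+w(-a))$ is bounded below by a positive constant.

*The polymer.* Here $x\in\mathbb R^2$, and $V\ge0$ is an even Schwartz function with $\int V=1$ and $\hat V\ge0$. With $B$ a standard Brownian motion,

$$
dX_t=\sqrt2\,dB_t-\nabla\eta_t(X_t)\,dt .
$$

*The anisotropic polymer.* This is defined in the same way, with drift $-(\partial_1\eta_t(X_t),0)$.

We call the first two models isotropic. Momenta lie in the torus $[-\pi,\pi]^2$ for the walk and in $\mathbb R^2$ for the polymers. Subscripts $1,2$ on vectors denote coordinates. Put $v=\hat V$, so that $0\le v\le1$, $v$ is integrable, and $v(q)=1+O(|q|)$.

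Let $\varepsilon(p)=2\sum_j(1-\cos p_j)$ for the walk and $\varepsilon(p)=|p|^2$ for the polymers. Let $\varepsilon_*=\varepsilon$ in the isotropic models and $\varepsilon_*(p)=p_1^2$ in the anisotropic model. The initial potential has the centred Gaussian law $\mu$ with spectral measure

$$
m(dq)=\frac{g\,v(q)\,dq}{(2\pi)^2\varepsilon_*(q)} .
$$

Only its gradient is defined and used, and in the anisotropic model only $\partial_1\eta_0$. This field almost surely grows at most like $\sqrt{\log|x|}$, so there is no explosion. Expectations include the average over $\eta_0$. We write $\zeta_t=\eta_t(X_t+\cdot)$.

### 3.2 Kernels and the generator

The Wiener–Itô expansion [11] identifies $F\in L^2(\mu)$ with a kernel $F(\sigma)$ on finite sets of momenta, with

$$
\|F\|^2=\int|F(\sigma)|^2d\sigma,\qquad\int d\sigma=\sum_{n\ge0}\frac1{n!}\int dm^{\otimes n}.
$$

We also use $\|\cdot\|$ for the $L^2$ norm of a random variable. The constant function $\mathbf 1$ has kernel $1_{\sigma=\varnothing}$. Writing $\sigma q=\sigma\cup\{q\}$, we have

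$$
\int d\tau\sum_{q\in\tau}\Phi(\tau\setminus q,q)=\int d\sigma\int\Phi(\sigma,q)\,m(dq). \tag{3.2}
$$

Fix a momentum $k\ne0$, and set

$$
Z_t=e^{ik\cdot X_t},\qquad P_\sigma=k+\sum_{q\in\sigma}q,\qquad\|F\|_\pm^2=\int\varepsilon(P_\sigma)^{\pm1}|F(\sigma)|^2d\sigma .
$$

The vertex is $\Gamma(q,P)=\frac12[\varepsilon_*(q+P)-\varepsilon_*(q)-\varepsilon_*(P)]$. It equals $q\cdot P$ or $q_1P_1$ for the two polymers. Define $SF(\sigma)=\varepsilon(P_\sigma)F(\sigma)$ and

$$
AF(\sigma)=\sum_{q\in\sigma}\Gamma(q,P_{\sigma\setminus q})F(\sigma\setminus q)-\int\Gamma(q,P_\sigma)F(\sigma q)\,m(dq). \tag{3.3}
$$

By (3.2), $A$ is skew-symmetric. It changes the parity of $|\sigma|$.

For the walk and a unit vector $e\in\mathbb Z^2$, let $\omega_e=\zeta(0)-\zeta(e)$. Let $\nabla_e$ multiply kernels by $e^{iP_\sigma\cdot e}-1$, and put $S_w=-\sum_ew_0(\omega_e)\nabla_e$. For the polymers, put $S_w=S$. We call $F$ *admissible* if its kernel is supported on sets of bounded cardinality and bounded momenta.

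**Lemma 3.1.** *The generator of $(X_t,\zeta_t)$ maps $e^{ik\cdot x}F(\zeta)$ to $e^{ik\cdot x}(A-S_w)F(\zeta)$. Dynkin's formula holds for admissible $F$.*

*Proof.* The Brownian motion, or the even part of the rates, contributes $-S_w$. The drift contributes $-\nabla\zeta(0)\cdot(\nabla+ik)$, or its first-coordinate term, or $\frac12\sum_e\omega_e\nabla_e$. By the product formula for Wiener chaos, in each case this acts as

$$
\sum_{q\in\sigma}\Gamma(q,P_{\sigma\setminus q})F(\sigma\setminus q)+\int\Gamma(-q,P_\sigma+q)F(\sigma q)\,m(dq).
$$

The growth (3.1) contributes the derivative in the direction $gV$, which is $\int\varepsilon_*(q)F(\sigma q)m(dq)$. Since $\Gamma(-q,P+q)+\varepsilon_*(q)=-\Gamma(q,P)$, the sum is (3.3).

Dynkin's formula holds for polynomials in finitely many smooth linear functionals of the field. All operators involved are bounded on each class of admissible kernels with fixed bounds; for $S_w$ this uses hypercontractivity. The formula therefore extends by density, using the stationarity proved independently in Lemma 5.1. ∎

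### 3.3 The trial function

Fix $r$ with $0<|k|\le r\le1$. Let $\chi$ equal $0$ on $[0,10]$ and $1$ on $[20,\infty)$, with linear interpolation. Set $s_\varnothing=r$, and $s_\sigma=|P_\sigma|$ for $\sigma\neq\varnothing$. Given $\sigma$ and a further momentum $q$, we abbreviate

$$
P=P_\sigma,\qquad s=s_\sigma,\qquad u=q+\tfrac12P,\qquad Q=q+P .
$$

In the isotropic models we introduce an auxiliary parameter $\nu\ge1$, which serves to treat large $g$, and define

$$
D(\rho)=\Big(\nu^2+\frac g{2\pi}\log\frac1\rho\Big)^{1/2},\qquad
\chi_\sigma(q)=\chi\Big(\frac{|u|}s\Big)\chi\Big(\frac1{|u|}\Big),\qquad
H_\sigma(q)=\chi_\sigma(q)\frac{\varepsilon(Q)-\varepsilon(q)}{2D(|u|)} .
$$

In the anisotropic model we take $\nu=1$ and

$$
D(\rho)=\Big(1+\frac{3g}{4\pi}\log\frac1\rho\Big)^{2/3},\qquad
\chi_\sigma(q)=\chi\Big(\frac{|u_1|}s\Big)\chi\Big(\frac1{|u|}\Big),\qquad
H_\sigma(q)=\chi_\sigma(q)\frac{u_1^3P_1}{\mathsf d(u)},
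$$

where $\mathsf d(u)=D(|u_1|)u_1^2+u_2^2$. The respective flow equations are

$$
-\rho D'(\rho)=\frac g{4\pi D(\rho)},\qquad-\rho D'(\rho)=\frac g{2\pi\sqrt{D(\rho)}} . \tag{3.4}
$$

In both cases $H_\sigma$ is odd as a function of $u$:

$$
H_\sigma(-P-q)=-H_\sigma(q). \tag{3.5}
$$

The empty set is a *chain*. If $\sigma$ is a chain and $\chi_\sigma(q)>0$, then $\sigma q$ is a chain with *last element* $q$. In that case $|q|/|u|$ and $|Q|/|u|$ lie in $[0.95,1.05]$, so

$$
9.5\,s\le|q|,|Q|\le\tfrac19,\qquad0.9\le|Q|/|q|\le1.11 . \tag{3.6}
$$

In the anisotropic model, (3.6) also holds with $q_1,Q_1$ in place of $q,Q$. Successive elements of a chain thus increase in size by a factor of at least $8$. In particular, a chain determines its ordering, has $s_\sigma\ge r$, and has length $O(1+\log(1/r))$.

The trial function $f$ vanishes off chains, and is defined on them by

$$
f(\varnothing)=1,\qquad f(\sigma q)=\frac{H_\sigma(q)}{\varepsilon_*(Q)}f(\sigma). \tag{3.7}
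$$

It is admissible and has a real kernel.

## 4 Main results

### 4.1 Displacement

**Theorem 4.1.** *For the walk and the isotropic polymer, and for every $g>0$, there are $c,C,t_0>0$ such that, for $t\ge t_0$,*

$$
c\,t\sqrt{\log t}\le\mathbb E|X_t|^2\le C\,t\sqrt{\log t},\qquad\mathbb P\big(|X_t|\ge c\,t^{1/2}(\log t)^{1/4}\big)\ge c .
$$

For weak repulsion, the second-order flow is accurate uniformly in time.

**Theorem 4.2.** *For the isotropic polymer, let $D_t=(1+\frac g{4\pi}\log t)^{1/2}$. There are $\delta,C>0$, depending only on $V$, such that for $g\le\delta$, $t\ge1$ and $|k|\le t^{-1/2}$,*

$$
\Big|\frac{\mathbb E|X_t|^2}{4tD_t}-1\Big|\le C\sqrt g,\qquad
\big\|\mathbb E[e^{ik\cdot X_t}\mid\eta_0]-e^{-tD_t|k|^2}\big\|\le C\sqrt{g\,tD_t}\,|k| .
$$

**Theorem 4.3.** *For the anisotropic polymer and every $g>0$, let $D_t=(1+\frac{3g}{8\pi}\log t)^{2/3}$. As $t\to\infty$,*

$$
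\mathbb EX_{t,1}^2=2tD_t\big(1+O((\log t)^{-1/9})\big).
$$

*The finite-dimensional distributions of $\big(X_{st,1}/\sqrt{2tD_t},\,X_{st,2}/\sqrt{2t}\big)_{s\ge0}$ converge to those of standard planar Brownian motion.*

### 4.2 The remainder estimate

The theorems follow from the fact that $f$ is an approximate eigenfunction. Let $\lambda=D(r)\varepsilon(k)$ in the isotropic models and $\lambda=D(r)k_1^2+k_2^2$ in the anisotropic model.

**Proposition 4.4.** *For $0<|k|\le r\le1$, there are $R,R'\in L^2(\mu)$, with $R'$ supported on singletons, such that*

$$
(A-\nu S)f=-\lambda\mathbf 1+R+R' . \tag{4.1}
$$

*With $\varrho=\|R\|_-+r\|f-\mathbf 1\|+r^{-1}\|R'\|$, we have*

$$
\big|\sqrt\nu\,\|f\|_+-\sqrt\lambda\,\big|\le2\varrho , \tag{4.2}
$$

*and the following bounds hold.*

*(a) In the isotropic models there are $\delta,C>0$, depending only on $V$, such that $\varrho\le C\sqrt{g\lambda}$ whenever $g\le\delta\nu$.*

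*(b) In the anisotropic model, $\varrho\le C|k_1|D(r)^{1/3}$, with $C$ depending only on $g$ and $V$.*

## 5 Time reversal and martingales

### 5.1 Time reversal

The following symmetry is from [10, 15]. We include a proof that covers all three models.

**Lemma 5.1.** *Fix $t$, and let $\tilde X_s=X_{t-s}-X_t$ and $\tilde\eta_s=-\eta_{t-s}(X_t+\cdot)$. Then $(\tilde X_s,\tilde\eta_s)_{s\le t}$ has the law of $(X_s,\eta_s)_{s\le t}$. In particular, $\zeta_t$ is stationary and $X_t$ has stationary increments.*

*Proof.* The reversed pair satisfies (3.1). Let $\Delta_*$ have symbol $-\varepsilon_*$, and put $J=-\int_0^t\Delta_*\eta_s(X_s)ds$. For a fixed path, the Cameron–Martin formula and the invariance of $\mu$ under translation and change of sign give $\mu(d\tilde\eta_0)=e^{-J}\mu(d\eta_0)$.

Given $\eta_0$, the path has a density with respect to free motion, whose law is invariant under reversal. For a polymer with drift $b$, Girsanov's formula in Stratonovich form gives the density

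$$
\exp\Big(\tfrac12\int b\circ dX-\tfrac14\int|b|^2ds-\tfrac12J\Big).
$$

Reversal preserves the two integrals and changes the sign of $J$, so it multiplies the density by $e^J$.

For the walk, reversal preserves the rate of each jump that is made. It changes the total jump rate from $\sum_ew(\omega_e)$ to $\sum_ew(-\omega_e)=\sum_ew(\omega_e)+\Delta_*\zeta(0)$. The density is again multiplied by $e^J$.

In each case the joint law is therefore invariant. Finally, $\zeta_t=-\tilde\eta_0$ has law $\mu$. ∎

### 5.2 Martingale estimates

We use the forward–backward martingale method; see [12].

**Lemma 5.2.** *If $h\in L^2(\mu)$, and if $F\in L^2(\mu)$ is supported on chains, then*

$$
\Big\|\int_0^tZ_sh(\zeta_s)ds\Big\|\le C\sqrt t\,\|h\|_-, \tag{5.1}
$$

$$
\Big\|Z_tF(\zeta_t)-F(\zeta_0)-\int_0^tZ_s(AF)(\zeta_s)ds\Big\|\le C\sqrt t\,\|F\|_+ . \tag{5.2}
$$

*For the polymers, $C=\sqrt2$. For the walk, $C$ depends only on $w$ and $g$.*

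*Proof.* For admissible $F$, let

$$
M_t=Z_tF(\zeta_t)-F(\zeta_0)-\int_0^tZ_s(A-S_w)F(\zeta_s)ds \tag{5.3}
$$

be its Dynkin martingale. Apply Lemma 3.1 also to the reversed process and the function $F(-\zeta)$, whose kernel is $(-1)^{|\sigma|}F(\sigma)$. This sign anticommutes with $A$ and commutes with $S_w$. After multiplication by $Z_t$, the terminal value of the reversed martingale is

$$
N_t=F(\zeta_0)-Z_tF(\zeta_t)+\int_0^tZ_s(A+S_w)F(\zeta_s)ds .
$$

The variable in (5.2) is $\frac12(M_t-N_t)$, and $\frac12(M_t+N_t)=\int_0^tZ_sS_wF(\zeta_s)ds$. For the polymers, $\|M_t\|^2=\|N_t\|^2=2t\|F\|_+^2$. This proves (5.2), and proves (5.1) for $h=SF$.

For the walk,

$$
\|M_t\|^2+\|N_t\|^2=2t\sum_e\mathbb E\big[w_0(\omega_e)|\nabla_eF|^2\big].
$$

Let $\mathsf a$ be the annihilation part of multiplication by $\omega_e$. Suppose that $G$ is supported on sets with $\sum_{q\in\sigma}|q|\le1$, as is the case for chains. Then

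$$
|\mathsf aG(\sigma)|^2\le\int\frac{|1-e^{iq\cdot e}|^2}{|q|}m(dq)\int|q|\,|G(\sigma q)|^2m(dq).
$$

By (3.2), $\|\mathsf aG\|\le C\|G\|$, and $\mathsf aG$ has the same support property. Normal ordering expresses $\mathbb E[\omega_e^{2n}|G|^2]$ as a linear combination of the inner products $\langle\mathsf a^iG,\mathsf a^jG\rangle$, so it is at most $C_n\|G\|^2$. Since $\sum_e\|\nabla_eF\|^2=2\|F\|_+^2$, this proves (5.2).

To obtain (5.1) for the walk with $h=SF$, put $\Phi_s(x)=e^{ik\cdot x}F(\eta_s(x+\cdot))$ and

$$
\xi_s(x,y)=\frac{\Phi_s(y)-\Phi_s(x)}{w_0(\eta_s(x)-\eta_s(y))}=-\xi_s(y,x).
$$

Add the compensated sums of $\xi$ over the jumps of the forward path and of the reversed path. The jump terms cancel, and what remains is $2\int_0^tZ_sSF(\zeta_s)ds$. The second moments of the two compensated sums add up to $2t\sum_e\mathbb E[|\nabla_eF|^2/w_0(\omega_e)]\le Ct\|F\|_+^2$.

In all models, any $h$ with $\|h\|+\|h\|_-<\infty$ is a limit in both norms of functions $SF$ with $F$ admissible. This completes the proof. ∎

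### 5.3 Proof of Theorem 4.1

Take $\nu=\max\{1,g/\delta\}$ and $r=t^{-1/2}$, and write $\lambda_t=D(t^{-1/2})\varepsilon(k)$. Constants may now depend on $g$. By Proposition 4.4, $\varrho+\|f\|_+\le C\sqrt{\lambda_t}$.

Apply (5.2) to $f$, and substitute $Af=\nu Sf-\lambda_t\mathbf 1+R+R'$. We bound the integrals of $Sf$ and $R$ by (5.1), and those of $\mathbf 1$ and $R'$ by the triangle inequality. This gives

$$
\sup_{s\le t}\|Z_s-1\|\le C_1\big(\sqrt{t\lambda_t}+t\lambda_t\big)\qquad(|k|\le t^{-1/2}). \tag{5.4}
$$

Divide by $|k|$ and let $k\to0$ along a coordinate axis. Fatou's lemma gives $\mathbb E|X_t|^2\le CtD(t^{-1/2})$, which is the upper bound.

For the lower bound, split kernels according to the parity of $|\sigma|$. The even part of (4.1) is

$$
Af_{\rm odd}=\nu Sf_{\rm even}-\lambda_t\mathbf 1+R_{\rm even}.
$$

Apply (5.2) to $f_{\rm odd}$, and use (5.1) and $\|f_{\rm odd}\|\le\|f-\mathbf 1\|$. After increasing $C_1$, we obtain

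$$
\Big\|\frac1t\int_0^tZ_s\,ds\Big\|\le\frac{C_1}{\sqrt{t\lambda_t}}\qquad(|k|\le t^{-1/2}). \tag{5.5}
$$

Let $T=nt$, with $n$ an integer to be fixed, and choose $k$ so that $T\lambda_T=16C_1^2$. Since $D(T^{-1/2})\to\infty$, we have $|k|\le T^{-1/2}$ for large $t$. By (5.5) at time $T$, $\sup_{s\le T}\|Z_s-1\|\ge\frac34$.

On the other hand, $t\lambda_t\le16C_1^2/n$. Fix $n$ so large that the right-hand side of (5.4) is at most $\frac14$. Stationarity of the increments then gives

$$
\tfrac34\le\sup_{s\le T}\|Z_s-1\|\le n\|Z_t-1\|+\tfrac14 .
$$

With $a=1/(4n)$, it follows that

$$
4a^2\le\|Z_t-1\|^2\le a^2+4\,\mathbb P(|k\cdot X_t|>a).
$$

Since $|k|^{-2}$ is of order $t\sqrt{\log t}$, both lower bounds follow. ∎

### 5.4 Proof of Theorems 4.2 and 4.3

Take $\nu=1$ and $r=b\,t^{-1/2}\le1$, with $b\ge1$. Let $M$ be the martingale (5.3) for $f$. By (4.1) and (5.1),

$$
\sup_{s\le t}\Big\|Z_s-1+\lambda\int_0^sZ_{s'}ds'-M_s\Big\|\le Cb\sqrt t\,\varrho . \tag{5.6}
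$$

By (4.2), $\|M_t\|=\sqrt{2t\lambda}+O(\sqrt t\varrho)$. For $b=1$ we deduce that

$$
\big|\,\|Z_t-1\|-\sqrt{2t\lambda}\,\big|\le t\lambda+C\sqrt t\,\varrho .
$$

Divide by $|k|$ and let $k\to0$ along the $j$th axis. Then $\|Z_t-1\|/|k|\to\|X_{t,j}\|$, by Fatou's lemma and $|e^{ix}-1|\le|x|$. Parts (a) and (b) of Proposition 4.4 give the two variance statements.

Next, let $\varphi_s=\mathbb E[Z_s\mid\eta_0]$ and $\psi_s=\varphi_s-1+\lambda\int_0^s\varphi_{s'}ds'$. Since $\mathbb E[M_s\mid\eta_0]=0$, (5.6) bounds $\|\psi_s\|$. Solving for $\varphi$ gives

$$
\|\varphi_t-e^{-t\lambda}\|=\Big\|\psi_t-\lambda\int_0^te^{-\lambda(t-s)}\psi_s\,ds\Big\|\le Cb\sqrt t\,\varrho . \tag{5.7}
$$

With $b=1$, this completes the proof of Theorem 4.2.

For Theorem 4.3, fix $s>0$ and $\xi\ne0$. Apply (5.7) at time $st$, with $k=(\xi_1/\sqrt{2tD_t},\xi_2/\sqrt{2t})$ and $b=1+\sqrt s|\xi|$. Then $st\lambda\to s|\xi|^2/2$, and the error is $O(D_t^{-1/6})$. By the Markov property and stationarity, the characteristic function of each rescaled increment, conditioned on the past, converges in $L^2$ to its Gaussian value. Successive conditioning gives convergence of the finite-dimensional distributions. ∎

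## 6 Analysis of the remainder

We now prove Proposition 4.4. In the isotropic models we assume $g\le\nu$, and constants depend only on $V$. In the anisotropic model they may also depend on $g$. Let

$$
|p|_*=\varepsilon_*(p)^{1/2},\qquad\mathcal E=\int|P_\sigma|_*^2f(\sigma)^2d\sigma .
$$

Thus $\mathcal E=\|f\|_+^2$ in the isotropic models. We repeatedly use

$$
|\Gamma(q,P)|\le C|q|_*|P|_*,\qquad|q|_*^2\,m(dq)\le g\,v(q)\,dq. \tag{6.1}
$$

### 6.1 Decomposition

Set $K(\varnothing)=\lambda$. For a chain $\sigma q$ with last element $q$, let $K(\sigma q)$ be $D(|u|)\varepsilon(Q)$ in the isotropic models and $D(|u_1|)Q_1^2+Q_2^2$ in the anisotropic model. For a chain $\sigma$, define

$$
\Theta_\sigma(q)=\Gamma(q,P)-\frac{K(\sigma q)H_\sigma(q)}{\varepsilon_*(Q)},\qquad
\Sigma_\sigma=\int\frac{\Gamma(q,P)H_\sigma(q)}{\varepsilon_*(Q)}\,m(dq),
$$

where the subtracted term is zero if $\chi_\sigma(q)=0$. By (3.3) and (3.7), equation (4.1) holds with $R=R_0+R_1+R_2$, where

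$$
\begin{aligned}
R_0(\sigma)&=\big[K(\sigma)-\nu\varepsilon(P_\sigma)-\Sigma_\sigma\big]f(\sigma),\\
R_1(\sigma)&=-\int\Gamma(q,P_\sigma)f(\sigma q)\,1_{\{q\text{ is not last in }\sigma q\}}\,m(dq),\\
R_2(\tau)+R'(\tau)&=\sum_{q\in\tau}\Theta_{\tau\setminus q}(q)f(\tau\setminus q).
\end{aligned}
$$

Here $R'$ is the restriction of the last sum to singletons $\{q\}$ with $|q|\le21r$.

Pair (4.1) with $f$. Since $\langle f,Af\rangle=0$,

$$
\big|\nu\|f\|_+^2-\lambda\big|\le\|f\|_+\|R\|_-+\|f-\mathbf 1\|\|R'\|\le\varrho\|f\|_++\varrho^2 .
$$

This implies (4.2), so it remains to bound $\varrho$.

We first show that

$$
|\Theta_\sigma(q)|\le C|q|_*|P|_*\,\theta,\qquad\theta=\min\{1,s/|q_1|\}+1_{|q|\ge1/21}. \tag{6.2}
$$

The term subtracted in $\Theta_\sigma$ equals $\chi_\sigma(q)[\Gamma(q,P)+O(s|P|_*)]$. In the isotropic models the error is exactly $\frac12\varepsilon(P)$. In the anisotropic model this follows because $q_1/u_1$, $Q_1/u_1$ and $K(\sigma q)/\mathsf d(u)$ are all $1+O(s/|u_1|)$ on the support of $\chi_\sigma$. On that support $|q|_*\ge cs$, so the error obeys (6.2). Finally, $\chi_\sigma(q)<1$ implies $|q_1|\le21s$ or $|q|\ge1/21$, so $(1-\chi_\sigma)\Gamma$ obeys (6.2) as well.

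For nonempty $\tau$, let $\ell(\tau)=\max_{p\in\tau}|p|$. We call $\tau$ *singular* if $|P_\tau|<\ell(\tau)/10$. Let $R_2^{\rm sing}$ and $R_2^{\rm reg}$ be the restrictions of $R_2$ to singular and nonsingular sets.

**Lemma 6.1.** *In all three models,*

$$
r^{-2}\|R'\|^2+r^2\|f-\mathbf 1\|^2+\|R_1\|_-^2+\|R_2^{\rm reg}\|_-^2\le Cg\,\mathcal E .
$$

*Proof.* *Bound on $R'$.* By (6.1) and (6.2), $\|R'\|^2\le Cg|k|_*^2r^2\le Cg\,r^2\mathcal E$.

*Bound on $f-\mathbf 1$.* We have $|H_\sigma(q)|/\varepsilon_*(Q)\le C|q|_*|P|_*|u|^{-2}$, with support in $|u|\ge r$. Integration over the last element of the chain gives

$$
\|f-\mathbf 1\|^2\le Cg\,\mathcal E\int_{|u|\ge r}|u|^{-4}du\le Cg\,r^{-2}\mathcal E .
$$

*Bound on $R_1$.* Suppose that $\tau=\sigma q$ is a chain in which $q$ is not last. By (3.6), $|q|\le|P_\tau|/8$, and in the anisotropic model also $|q|\le|P_{\tau,1}|/8$. Hence $|q|\le|P_\sigma|$, $|P_\sigma|\asymp|P_\tau|$ and $|P_\sigma|_*\asymp|P_\tau|_*$. The Cauchy–Schwarz inequality gives

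$$
|R_1(\sigma)|^2\le\int_{|q|\le|P_\sigma|}\frac{\Gamma(q,P_\sigma)^2}{|q|}m(dq)\int|q|f(\sigma q)^2\,1_{\{q\text{ not last}\}}\,m(dq).
$$

The first factor is at most $Cg|P_\sigma|_*^2|P_\sigma|$. By (3.2),

$$
\|R_1\|_-^2\le Cg\int|P_\tau|_*^2f(\tau)^2\sum_{q\in\tau}\frac{|q|}{|P_\tau|}\,d\tau\le Cg\,\mathcal E .
$$

*Bound on $R_2^{\rm reg}$.* A contributing set $\tau=\sigma q$ is a chain together with one further momentum. Therefore $\sum_{p\in\tau}|p|\le3\ell(\tau)$ and $\ell(\tau)\asymp|q|+s$. By the Cauchy–Schwarz inequality,

$$
|R_2(\tau)|^2\le3\ell(\tau)\sum_{q\in\tau}|q|^{-1}\Theta_{\tau\setminus q}(q)^2f(\tau\setminus q)^2 .
$$

For nonsingular $\tau$ we have $\varepsilon(P_\tau)\ge c\,\ell(\tau)^2$. With (3.2), (6.1) and (6.2), this gives

$$
\|R_2^{\rm reg}\|_-^2\le Cg\int d\sigma\,|P|_*^2f(\sigma)^2\int\frac{\theta^2v(q)\,dq}{|q|(|q|+s)} .
$$

The inner integral is bounded uniformly in $s$. Indeed, $\int\min\{1,s^2/q_1^2\}\,|q|^{-1}(|q|+s)^{-1}dq$ is finite and independent of $s$ by scaling, and $v$ is integrable. ∎

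The next lemma exhibits the cancellation described in Section 2.

**Lemma 6.2.** *If $R_2^{\rm sing}(\tau)\neq0$, then $\tau=\sigma pq$, where $\sigma p$ is a chain with last element $p$. With $P=P_\sigma$ and $z=P_\tau$, we have $0.8\le|q|/|p|\le1.25$, $|z|\le|p|/8$, and*

$$
R_2(\tau)=f(\sigma)\Big[\frac{\Gamma(q,P+p)}{\varepsilon_*(P+p)}H_\sigma(p)+\frac{\Gamma(p,P+q)}{\varepsilon_*(P+q)}H_\sigma(q)\Big],\qquad H_\sigma(q)=-H_\sigma(p-z). \tag{6.3}
$$

*Proof.* A singleton with $|q|>21r$ is nonsingular. So a contributing term has $\tau\setminus q=\sigma p$, a nonempty chain with last element $p$. We have $|P+p|/|p|\in[0.9,1.11]$ and $|P+p+q|<\frac1{10}\max\{|p|,|q|\}$. These imply the bounds on $|q|$ and $|z|$.

Every element of $\sigma$ has size at most $|p|/8$. Thus $p$ and $q$ are the two largest elements of $\tau$, and only their removal can contribute to $R_2(\tau)$.

The momentum $q$ is too small to extend $\sigma p$, so $\Theta_{\sigma p}(q)=\Gamma(q,P+p)$. The same holds with $p$ and $q$ exchanged if $\sigma q$ is a chain, and otherwise $H_\sigma(q)=0$. This proves the formula for $R_2$. The last identity is (3.5), since $q=-P-(p-z)$. ∎

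### 6.2 Proof of Proposition 4.4(a)

*Bound on $R_0$.* Put $\alpha=|u|+s/|u|$. On the support of $\chi_\sigma$:

- both $\Gamma(q,P)$ and $\frac12[\varepsilon(Q)-\varepsilon(q)]$ equal $u\cdot P+O(\alpha|u||P|)$;
- each of $\varepsilon(q)/|u|^2$, $\varepsilon(Q)/|u|^2$ and $v(q)$ equals $1+O(\alpha)$.

The integral of $\alpha|u|^{-2}$ over $s\le|u|\le1$ is bounded. So is the integral of $|u|^{-2}$ over the part of this annulus where $\chi_\sigma<1$. Integration in polar coordinates therefore gives

$$
\Sigma_\sigma=|P|^2\Big[\int_s^1\frac g{4\pi D(\rho)}\frac{d\rho}\rho+O(g/\nu)\Big], \tag{6.4}
$$

$$
\int\frac{H_\sigma(q)^2}{\varepsilon(Q)}m(dq)=|P|^2\Big[\frac{I(s)}{4\pi}+O(g/\nu^2)\Big],\qquad I(s)=\int_s^1\frac g{D(\rho)^2}\frac{d\rho}\rho . \tag{6.5}
$$

By (3.4), the integral in (6.4) is $D(s)-\nu$. We may replace $|P|^2$ by $\varepsilon(P)$ in (6.4), because $|P|^2(D(s)-\nu)\le C(g/\nu)s^2\log(1/s)\le Cg/\nu$. Also, (3.4) and (3.6) give $K(\sigma)=\varepsilon(P)[D(s)+O(g/\nu)]$.

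The marginal terms in $R_0$ therefore cancel, leaving $|R_0(\sigma)|\le C(g/\nu)\varepsilon(P)|f(\sigma)|$. Hence $\|R_0\|_-^2\le Cg\,\mathcal E$.

*Bound on $R_2^{\rm sing}$.* Multiply (6.5) by $f(\sigma)^2$ and integrate over $\sigma$. The left-hand side becomes at most $\mathcal E$, so

$$
\int|P_\sigma|^2f(\sigma)^2I(s_\sigma)\,d\sigma\le C\mathcal E . \tag{6.6}
$$

The function $\Gamma(\cdot,Q)$ has Lipschitz constant $C|Q|$, and $\Gamma(-Q,Q)=-\varepsilon(Q)$. Each fraction in (6.3) is thus $-1+O(|z|/|p|)$ whenever its factor $H_\sigma$ is nonzero.

By definition and (3.4), $|H_\sigma(y)|/|y|$ and $|\nabla H_\sigma(y)|$ are at most $C|P|/D(|p|)$ on the segment from $p$ to $p-z$. The leading terms of (6.3) combine to $H_\sigma(p-z)-H_\sigma(p)$, and we obtain

$$
|R_2(\tau)|\le C\,|z|\,\frac{|P||f(\sigma)|}{D(|p|)} .
$$

The factor $|z|$ cancels the singular weight in $\|\cdot\|_-$. The annulus available to $q$ has $m$-measure at most $Cg$, and $\int_{s\le|p|\le1}D(|p|)^{-2}m(dp)\le CI(s)$. By (3.2) and (6.6),

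$$
\|R_2^{\rm sing}\|_-^2\le Cg\int|P_\sigma|^2f(\sigma)^2I(s_\sigma)\,d\sigma\le Cg\,\mathcal E .
$$

With Lemma 6.1, we have proved that $\varrho\le C\sqrt g\,\|f\|_+$. If $g\le\delta\nu$ with $\delta$ small, (4.2) now gives $\sqrt\nu\|f\|_+\le2\sqrt\lambda$. This proves (a). ∎

### 6.3 Proof of Proposition 4.4(b)

We assume $k_1\ne0$, since otherwise $f=\mathbf 1$ and the remainders vanish.

*Bound on $\mathcal E$.* On the support of $\chi_\sigma$ we have $q_1Q_1=u_1^2-P_1^2/4\ge(1-\frac1{400})u_1^2$. Hence

$$
Q_1^2f(\sigma q)^2\,m(dq)\le1.01\,P_1^2f(\sigma)^2\,\frac{g\,u_1^2\,du}{(2\pi)^2\,\mathsf d(u)^2} .
$$

Integrate the last factor over $u_2$ and the sign of $u_1$, and put $\rho=|u_1|$. By (3.4), the result is

$$
\frac g{4\pi D^{3/2}}\frac{d\rho}\rho=\frac{|dD|}{2D}.
$$

The values of $\rho$ increase along a chain and lie in $[r,1]$. Summation over the length of the chain gives

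$$
\mathcal E\le k_1^2\sum_{n\ge0}\frac{(0.51\log D(r))^n}{n!}=k_1^2D(r)^{0.51}. \tag{6.7}
$$

*Bound on $R_0$.* By definition,

$$
\Sigma_\sigma=\frac{gP_1^2}{(2\pi)^2}\int\frac{u_1^3}{q_1Q_1^2}\,\frac{\chi_\sigma(q)v(q)}{\mathsf d(u)}\,du .
$$

The first fraction in the integrand is $1+O(s/|u_1|)$, and $v(q)=1+O(|u|)$. Since $\mathsf d(u)\ge|u|^2$, these errors contribute $O(1)$ to the integral. So does replacing $\chi_\sigma$ by the indicator of $s\le|u_1|\le1$. Integration over $u_2$ and (3.4) give

$$
\Sigma_\sigma=P_1^2\big[D(s)-1+O(1)\big].
$$

Thus $R_0(\varnothing)=O(k_1^2)$. For a chain with last element $q$,

$$
R_0(\sigma q)=Q_1^2\big[D(|u_1|)-D(|Q|)+O(1)\big]f(\sigma q).
$$

The bracket is $O(1+\log(|Q|/|Q_1|))=O(|Q|/|Q_1|)$. Therefore $\|R_0\|_-^2\le C\mathcal E$.

*Bound on $R_2^{\rm sing}$.* The two fractions in (6.3) are now $q_1/(P_1+p_1)$ and $p_1/(P_1+q_1)$. Put $\bar H(y)=|P_1||y_1|^3/\mathsf d(y)$. From the definition of $H_\sigma$,

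$$
|H_\sigma(y)|+|y_1||\partial_1H_\sigma(y)|+|y||\partial_2H_\sigma(y)|\le C\bar H(y).
$$

Suppose first that $|z_1|\le\frac1{10}\max\{|p_1|,|q_1|\}$. As in Lemma 6.2, $|q_1|\asymp|p_1|$ and $|z_1|\le|p_1|/8$. Then $\bar H\asymp\bar H(p)$ on the segment from $p$ to $p-z$. Each fraction is $-1+O(|z_1|/|p_1|)$ whenever its factor $H_\sigma$ is nonzero. The cancellation in (6.3) gives

$$
|R_2(\tau)|\le C|f(\sigma)|\bar H(p)\Big(\frac{|z_1|}{|p_1|}+\frac{|z|}{|p|}\Big).
$$

The square of the last factor has bounded integral against $|z|^{-2}dz$ over $\{|z_1|\le|p_1|,\ |z|\le|p|\}$. The integral of $|R_2|^2|z|^{-2}$ against $m(dq)$ is therefore at most $Cf(\sigma)^2\bar H(p)^2/p_1^2$.

In the complementary region we bound the two terms of (6.3) separately. By symmetry it suffices to treat the first. Here $|p_1|/10\le|z|\le|p|$, so (6.1) bounds its integral over $q$ by

$$
Cf(\sigma)^2\,\frac{\bar H(p)^2}{p_1^2}\log\frac{10|p|}{|p_1|} .
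$$

Combining the two regions and integrating over $p$ and $\sigma$, we find

$$
\|R_2^{\rm sing}\|_-^2\le C\mathcal E\int_{r\le|p_1|\le1}\frac{p_1^2}{\mathsf d(p)^2}\log\frac{10|p|}{|p_1|}\,dp
\le C\mathcal E\int_r^1\frac{\log(2D(\rho))}{D(\rho)^{3/2}}\frac{d\rho}\rho .
$$

For the second inequality we substituted $p_2=\sqrt{D(|p_1|)}\,|p_1|\,y$. By (3.4), the last integral is at most $C\log^2(2D(r))$.

Together with Lemma 6.1 and (6.7), these bounds give

$$
\varrho^2\le Ck_1^2D(r)^{0.51}\log^2(2D(r))\le Ck_1^2D(r)^{2/3}.
$$

This proves (b), and completes the proofs of Theorems 4.1–4.3. ∎
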